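# Motorcycle Graphs and Straight Skeletons in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the motorcycle graph of $n$ motorcycles with arbitrary real positions and velocities in $O(n\operatorname{polylog} n)$ expected time. The best previous bound was $O(n^{4/3+\varepsilon})$. Consequently, the straight skeleton of a non-degenerate polygon with any number of holes can also be computed in $O(n\operatorname{polylog} n)$ expected time.

## 1. Introduction

In the motorcycle graph problem, $n$ points start moving simultaneously, each at its own constant velocity. Each leaves a permanent track, and crashes when it meets the track of another. The task is to compute the final tracks. Eppstein and Erickson [5] introduced the problem to isolate the main difficulty in computing straight skeletons. The complexity of both problems is on Erickson's list of open problems [6].

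### Previous results

| Authors | Time for motorcycle graphs |
|---|---|
| Eppstein and Erickson [5] | $O(n^{17/11+\varepsilon})$ |
| Cheng and Vigneron [4] | $O(n^{3/2}\log n)$ |
| Vigneron and Yan [12]; also Mamano et al. [9] | $O(n^{4/3+\varepsilon})$ |
| **This paper** | $O(n\log^{15}n)$ expected |

Near-linear bounds were known only in special cases [5, 12]:

- all velocities lie in a halfplane;
- there are few distinct directions;
- the motorcycles start on the boundary of a simple polygon, move inside it, and have $O(\log n)$-bit coordinates.

For the straight skeleton of a non-degenerate polygon with $n$ vertices, $r$ of them reflex, the best bound was $O(n\log n\log r+r^{4/3+\varepsilon})$, by Cheng, Mencel and Vigneron [3]. For simple polygons, Bowers [2] obtained $O(n\log n+r^{4/3+\varepsilon})$. Both papers use a motorcycle graph algorithm as a black box.

### New results

We use the real RAM with random choices. We also allow *walls*, which are fixed segments on which motorcycles crash.

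**Theorem 1.** The motorcycle graph of $n$ motorcycles and walls in general position can be computed by a Las Vegas algorithm in $O(n\log^{15}n)$ expected time.

**Theorem 2.** The straight skeleton of a non-degenerate polygon with $n$ vertices and any number of holes can be computed by a Las Vegas algorithm in $O(n\log^{15}n)$ expected time.

As in earlier work, a polygon is *non-degenerate* if no two of its induced motorcycles collide. We do not improve the bound for degenerate polygons, where collisions create new motorcycles. We have not optimized the exponent 15.

### Approach

We take our vertical cuts from [3]. That paper cuts recursively along vertical lines through medians. It adds further noncrossing cuts, so that a cell which a skeleton edge merely passes through needs no more subdivision. All work on an edge is then charged to the logarithmically many cells containing its endpoints.

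We use a similar charging for the motorcycle graph itself, where one endpoint of each edge is unknown. We use it twice.

- **In space (Sections 3–4).** We cut slabs along the motorcycles' intended routes. A randomized rule charges the damage done by routes that are never completed to the slabs containing the crash points.
- **In time (Sections 5–6).** We cut time recursively into blocks, and charge conflicts between motorcycles to the blocks containing the crash times.

These two steps replace the two uses of range searching in [12], namely ray shooting and halving queries.

Keeping disjoint tentative tracks, and retracting both tracks in a conflict, is due to Vigneron and Yan [12]. Amortizing ray shooting against the splitting of hulls was used by Ishaque, Speckmann and Tóth [8] for rays that are never retracted. Advancing many binary searches with one cut is in the spirit of Megiddo [10].

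## 2. Preliminaries

Logarithms are binary, and $n$ is sufficiently large. An *object* is a motorcycle or a wall.

Motorcycle $i$ follows $p_i(t)=s_i+tv_i$ along the line $\ell_i$. Its crash time is $\kappa_i\in(0,\infty]$, and it is *alive* at time $t$ if $t<\kappa_i$. If $\ell_i$ and $\ell_j$ meet, define $t_{ij}$ by $p_i(t_{ij})=\ell_i\cap\ell_j$.

*General position* means the following (compare [12]).

- No wall or line $\ell_i$ is vertical.
- The walls are pairwise disjoint and contain no starting point.
- No $\ell_i$ contains a wall endpoint or another starting point.
- No point of $\ell_i$ lies on two of the other lines and walls.
- We always have $t_{ij}\ne t_{ji}$.

No motorcycle then crashes at another's crash point, so we omit crash points from tracks. The *track of $i$ at time $t$* is $\{p_i(t'):0\le t'\le t,\ t'<\kappa_i\}$. Two motorcycles cannot both pass through the same point, so

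$$t_{ij},t_{ji}\ge0\quad\Longrightarrow\quad \kappa_i\le t_{ij}\ \text{ or }\ \kappa_j\le t_{ji}. \tag{1}$$

We fix a time $T$ later than every crash. It can be found in $O(n\log n)$ time from a bounding box of the vertices of the arrangement of all supporting lines [12]. An open end of a segment is represented by a symbolic infinitesimal shortening.

We use two known data structures.

- **Dynamic hulls [11].** A set of at most $n$ points in the plane can be maintained with $O(\log^2n)$ time per insertion or deletion, and $O(\log n)$ time per extreme-point query.
- **Connected ray shooting [7].** A connected planar subdivision of size $O(n)$ can be maintained under insertions and deletions of edges and vertices that keep it connected. Updates and ray-shooting queries take $O(\log^2n)$ time.

## 3. Cutting space

### 3.1 Slabs and chords

The *anchor* of a motorcycle is its starting point. The anchor of a wall is one of its endpoints.

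Take a vertical slab whose interior contains all walls and all segments $p_i([0,T])$. Recursively split each slab by the vertical line through the median anchor in its interior, until no interior anchors remain. The resulting *slab tree* has at most $2n+1$ nodes and $H=O(\log n)$ levels. If $n_\sigma$ is the number of anchors interior to $\sigma$, then $\sum_\sigma n_\sigma\le nH$.

If the ray of $i$ spans $\sigma$, its part in $\sigma$ is the *chord* $(i,\sigma)$. A chord has an entry time and an exit time. It is *true* if its exit time is less than $\kappa_i$, and *false* otherwise. The algorithm does not know in advance which chords are true, but this depends only on the input.

Two chords of $\sigma$ *cross* if their lines are distinct and meet in the interior of $\sigma$. By (1), **two true chords never cross**.

### 3.2 Offering a chord to a slab

Each internal node $\sigma$ keeps an array $\pi_\sigma$ of its interior anchors. It also keeps a multiset $F_\sigma$ of noncrossing chords, initially empty and sorted from bottom to top. Each $f\in F_\sigma$ has a counter and a rank $\rho(f)$. We maintain this invariant:

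> The anchors of $\sigma$ below $f$ occupy exactly the first $\rho(f)$ positions of $\pi_\sigma$.

A chord $g$ is *offered* to $\sigma$ as follows.

1. **If $g$ crosses some $f\in F_\sigma$,** reject $g$ and decrement the counter of one such $f$. If that counter reaches zero, *evict* $f$.
2. **Otherwise,** the anchors between the two neighbours of $g$ in $F_\sigma$ form an interval of $\pi_\sigma$, called the *gap*. A missing neighbour imposes no restriction. The chord $g$ divides the gap into two parts. Let $u$ be the size of the smaller part, and let the *weight* $w$ be the least power of two greater than $u$. Accept $g$ with probability $1/w$, and otherwise reject it. On acceptance, insert $g$ with counter $w$, and restore the invariant by at most $u$ swaps inside the gap.

A leaf accepts every offer and never evicts. A *failure* is a rejection or an eviction.

**Implementation.** Locate $g$ in $F_\sigma$ along the middle line of the slab. If $g$ crosses any member, it crosses one of its neighbours there, because the members do not cross each other.

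Keep a balanced tree over the positions of $\pi_\sigma$, with a dynamic hull of the corresponding anchors at each node. A swap costs $O(\log^3n)$. By descending this tree, we can report up to $X$ anchors of the gap on a given side of $g$ in $O(X\log^2n)$ time.

In case 2, draw a power of two $X\le2n$ with $\Pr[X\ge2^k]=2^{-k}$ whenever $1\le 2^k\le2n$. Report up to $X$ anchors on each side, and accept if one side has fewer than $X$. This happens exactly when $w\le X$, which has probability $1/w$. Since $\mathbb E X=O(\log n)$, an offer takes $O(\log^3n)$ expected time, apart from its swaps.

**Lemma 3.** Consider any adaptively chosen sequence of offers to $\sigma$, of bounded length. Let $D$ be the number of offers of false chords. The expected number of failures and the expected number of swaps are each at most $3\,\mathbb E D+2n_\sigma\log n$.

*Proof.* Conditioned on the past, each offer in case 2 contributes expected accepted weight exactly 1.

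Let $A$ count the offers in case 1. In each of them, $g$ or $f$ is false. The number with $f$ false is at most the total weight of accepted false chords. The expectation of that weight equals the expected number of false offers in case 2. Adding the false offers in case 1 gives $\mathbb EA\le\mathbb ED$.

Let $V$ be the total weight of accepted chords with $u\ge1$. Evicted chords contribute at most $A$ to $V$.

List the chords that are never evicted, in order of acceptance. They successively refine a partition of the $n_\sigma$ anchors. When one of them was accepted, all its predecessors in the list were present. Its gap was therefore contained in the part that it splits in this refinement, and its value $u$ is at most the size of the smaller resulting part. An anchor lies in the smaller part at most $\log n$ times. Since $w\le2u$ when $u\ge1$,

$$V\le A+2n_\sigma\log n.$$

There are at most $V$ swaps. Case 1 causes at most $2A$ failures. Case 2 rejects only when $u\ge1$, and the expected number of such offers equals $\mathbb EV$. The bounds follow. ∎

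### 3.3 Windows

We must offer few false chords, while letting each motorcycle look far ahead.

The part of the root slab ahead of $s_i$ is a union of at most $H$ node slabs. Motorcycle $i$ keeps these on a stack, with the nearest on top. The top slab is its current *window*. The time at which its ray exits the window is its *horizon*.

Number the windows of $i$ by $k=0,1,\dots$. Window $k$ has a *quota* of $2^{\lfloor k/(50H)\rfloor}$ offers. The rules are as follows.

- When a window $\omega$ opens, the chord $(i,\omega)$ becomes pending.
- Pending chords are offered one at a time, until no motorcycle has any left.
- When a chord $(i,\sigma)$ offered for the current window of $i$ fails, the chords of $i$ in the two children of $\sigma$ become pending. Evictions of chords from earlier windows are ignored.
- If an offer would exceed the quota, the window *overflows* instead. Discard its pending chords, replace it on the stack by its two children, and open the nearer child.
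- The main algorithm may *advance* $i$, which pops its window and opens the next. It does so only when $i$ is known to be alive at its horizon.

A leaf window never overflows. When nothing is pending, the route of $i$ across its window is tiled by accepted, unevicted chords, called its *pieces*. Note that one motorcycle's offers can make another's horizon move backwards.

**Lemma 4.** Each motorcycle opens at most $W=O(\log^2n)$ windows. The expected total number of offers and swaps is $O(n\log^2n)$.

*Proof.* A stack holds at most $H$ initial slabs and at most $H$ others. A window offers each node at most once, so overflows stop once the quota reaches $2n+1$. This takes $O(H\log n)$ windows, and at most $2H$ more can follow.

Let $N_i$ count the offers of $i$, let $D_i$ count its false offers, and let $K$ be its last quota. Every window of $i$ has entry time less than $\kappa_i$. A window that makes a false offer also has exit time at least $\kappa_i$. Each level of the slab tree contains at most one such window, so $D_i\le HK$.

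If $K\ge2$, then $i$ has closed $50H$ windows of quota $K/2$. An overflow raises the stack height by one, and an advance lowers it by one. The height never exceeds $2H$, so at least $24H$ of these windows overflowed. Each of those made $K/2$ offers, giving $N_i\ge12HK$. Hence, whatever the value of $K$,

$$D_i\le H+N_i/12.$$

Let $N=\sum_iN_i$, which is bounded. Each opened window creates one pending chord, and each failure creates at most two. Lemma 3 gives

$$\mathbb EN\le nW+6\sum_i\mathbb ED_i+4nH\log n\le O(n\log^2n)+\tfrac12\mathbb EN.$$

Thus $\mathbb EN=O(n\log^2n)$. Lemma 3 then bounds the swaps. ∎

## 4. Shooting along a piece

The main algorithm keeps one *stored segment* per object, inside the root slab. One endpoint is the anchor, and the other is the *tip*. Stored segments are pairwise disjoint.

As in an interval tree [1], the *home* of a stored segment is the highest node whose splitting line it meets. A segment lies in the interior of a slab $\nu$ exactly when its home is in the subtree of $\nu$.

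The segments with home $\nu$, together with the splitting line and a bounding box, form a connected subdivision. We maintain a connected ray-shooting structure for it. Changing a stored segment costs $O(\log^2n)$ in these structures.

A *snapshot* is a copy of all arrays $\pi_\sigma$ and of every motorcycle's sorted list of pieces with their ranks, taken when nothing is pending.

Each snapshot has an *index* of the **current** stored segments. For every pair of nodes $\nu\subseteq\sigma$, take the stored segments interior to $\nu$. Put them in a binary trie, keyed by the positions of their anchors in the snapshot's copy of $\pi_\sigma$. Each nonempty trie node has a dynamic hull of the corresponding tips.

A segment occurs in $O(\log^3n)$ hulls. Changing a segment, or applying a swap to the snapshot, therefore costs $O(\log^5n)$. Building an index costs $O(n\log^5n)$.

**Lemma 5.** Let $q$ be a directed subsegment of a piece in an indexed snapshot. The first point of $q$ on a current stored segment, if any, can be found in $O(\log^3n)$ time.

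*Proof.* Let the piece be $(i,\sigma)$, and suppose that $q$ spans a node $\nu$. Then $\nu\subseteq\sigma$. A stored segment interior to $\nu$ meets $q$ exactly when one of the following holds:

- its anchor is below $\ell_i$ and its tip is on or above $\ell_i$;
- its anchor is above $\ell_i$ and its tip is on or below $\ell_i$.

The anchors below $\ell_i$ form a known prefix of the snapshot's array $\pi_\sigma$. So $O(\log n)$ extreme-point queries decide whether such a segment exists. If it does, call $\nu$ *positive*.

The relevant homes are the $O(\log n)$ nodes with an endpoint of $q$ in their interior, and the nodes of $O(\log n)$ maximal subtrees spanned by $q$. Shoot in the connected structure of every node of the first kind.

Among the roots of the spanned subtrees, find the first positive one along $q$, if any. Starting there, shoot in the structure of the current node and move to its first positive child along $q$. Stop when there is no positive child.

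The first hit within a subtree belongs either to its root or to the subtree of its first positive child. So the earliest hit found on $q$ is the answer. We use $O(\log n)$ tests and shots, each costing $O(\log^2n)$. ∎

## 5. Cutting time

### 5.1 The algorithm

We keep a *clock*, initially 0, and recursively process time intervals $B=(a,b]$ called *blocks*. The children of a block partition it. We regard blocks as nodes of the recursion tree, since a block may have a single child with the same interval.

Walls are stored in full. Each motorcycle has a *deadline* $z_i$, initially $\infty$, and is in one of three states.

| State | Stored segment |
|---|---|
| free (the initial state) | $p_i([0,\text{clock}])$ |
| leased until time $e_i$ | $\{p_i(t):0\le t\le e_i,\ t<z_i\}$ |
| finished | $p_i([0,z_i))$ |

A stored point is *old* if it is on a wall, or is a stored point $p_j(t)$ of motorcycle $j$ with $t\le\text{clock}$. Other stored points are *tentative*.

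We keep one indexed snapshot for each recursion depth. It is built when that depth is first reached. Later it is *refreshed* by replaying the swaps and piece changes made since its previous refresh. Every change of a stored segment is applied to all indexes.

Let $s=\lceil64\ln n\rceil$. We call $\mathrm{Run}((0,T],1)$. The second argument is a *budget*.

**Procedure $\mathrm{Run}(B=(a,b],Q)$.** The clock equals $a$ on entry and $b$ on return.

1. While some alive motorcycle has horizon at most $a$, advance it and process all pending chords. Then refresh the snapshot for this depth.

2. Give a *licence* to every free, unlicensed motorcycle whose horizon is at least $b$. The licence refers to this snapshot and lasts until $B$ ends. Let $U(B)$ be the set of free motorcycles that remain unlicensed.

3. Each licensed motorcycle $i$ that was free on entry makes one *attempt*: it finds the first stored point on $p_i((a,b])$.
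   - If there is none, lease $i$ until $b$.
   - If the point is old, set $z_i$ to the time at which $i$ reaches it, and lease $i$ until $b$.
   - If it is a tentative point of $j$, then $i$ and $j$ *conflict*. Revoke the lease of $j$, so that both are now free.

   Let $M(B)$ be the set of motorcycles in these conflicts. The conflicts partition $M(B)$ into pairs. The free motorcycles are now exactly $U(B)\cup M(B)$.

4. There are three cases.
   - If $U(B)=M(B)=\emptyset$, set the clock to $b$.
   - If $U(B)\ne\emptyset$, cut $B$ at a median of the horizons of $U(B)$. Run the two children in order, with budget 1.
   - Otherwise, draw $s$ independent uniform samples from $M(B)$. *Probe* each distinct sample as in Section 5.2, and cut $B$ at all the resulting proposals $m_i$. Run the children in order. A child starting at $a'$ gets budget $2Q$ if some sampled motorcycle $i$ is *capped* and satisfies $m_i\le a'$ and $m_i<\kappa_i$. Otherwise it gets budget 1.

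5. End the licences and the unrevoked leases issued by $B$. A motorcycle whose lease ends becomes finished if $z_i\le b$, and free otherwise.

A licence's snapshot is not refreshed while the licence lasts, and its pieces cover the motorcycle's route throughout the issuing block. Attempts and probes can therefore use Lemma 5 piece by piece, even if the motorcycle's horizon has since moved backwards.

**Lemma 6.** The following invariants hold.

1. Stored segments are pairwise disjoint.
2. If $z_i<\infty$, then $p_i(z_i)$ is an old point of another object. Deadlines never increase.
3. The old part of each motorcycle's stored segment is its true track at the clock time.

*Proof.* An attempt adds only points before its first hit, and a revocation removes only tentative points. Old points therefore stay stored, and an attempt by $i$ cannot get past $p_i(z_i)$. This preserves the first two invariants.

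The third needs checking only when the clock moves from $a$ to $b$. At that moment, every unfinished motorcycle is leased until at least $b$. The invariants at time $a$ give $\kappa_j\le z_j$ for all $j$. Hence every true track at time $b$ is contained in the corresponding stored segment.

Suppose $\kappa_i\le b$ and $\kappa_i<z_i$. Then $p_i(\kappa_i)$ is in the stored segment of $i$. It is also on a wall or on another true track, and hence in another stored segment. This contradicts disjointness. So either $\kappa_i=z_i$, or both exceed $b$, which proves the third invariant at time $b$. ∎

For $t\le\text{clock}$, we can thus test $t<\kappa_i$ by testing $t<z_i$. This implements the tests in steps 1 and 4. On termination, $z_i=\kappa_i$ for all $i$.

### 5.2 Probes

Let $U(B)=\emptyset$. The following definitions refer to the state just after step 3.

Let $I_j(B)=\{t:a<t\le e,\ t<z_j\}$, where $e=e_j$ if $j$ is leased and $e=b$ otherwise. For a leased motorcycle, these are exactly the times of its tentative points.

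For an alive motorcycle $i$, let $o_i(B)$ be the first time after $a$ at which $p_i$ meets an old point, or $\infty$ if there is none. By Lemma 6, $o_i(B)\le z_i$. Define

$$Z_i(B)=\{j\ne i:\ t_{ij}\in B,\quad t_{ij}<o_i(B),\quad t_{ji}\in I_j(B)\}.$$

If $i$ is not alive, put $Z_i(B)=\emptyset$.

Call $i$ *quiet* if $Z_i(B)=\emptyset$, or if $Z_i(B)=\{j\}$ with $t_{ji}>b$. A quiet motorcycle makes no proposal. Any other motorcycle has a *proposal* $m_i\in(a,b)$:

- If $Z_i(B)=\{j\}$, then $m_i=\min(t_{ij},t_{ji})$.
- Otherwise, $m_i$ is the $k$-th smallest of the times $t_{ij}$ with $j\in Z_i(B)$, where $k=\min(Q,\lfloor|Z_i(B)|/2\rfloor)$.

Call $i$ *capped* if $|Z_i(B)|\ge2Q+2$.

To *probe* $i\in M(B)$, list the successive hits along $p_i((a,b])$. Stop at an old point, at the end of the segment, or after $2Q+2$ tentative hits. This finds the leased members of $Z_i(B)$ up to the stopping point. Find the free members up to that point by testing all of $M(B)$.

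We now know either all of $Z_i(B)$, or at least its first $2Q+2$ members. This determines the proposal, and whether $i$ is capped.

## 6. The recursion is shallow

**Lemma 7.** Let $U(B)=\emptyset$, and let $B'$ be a proper descendant of $B$.

1. We have $U(B')=\emptyset$, and $Z_i(B')\subseteq Z_i(B)$ for every $i$.
2. Every conflict at $B'$ involves a member of $M(B)$.
3. If $i\in M(B)$ conflicts with $j$ at $B'$, in either role, then $j\in Z_i(B)$.

*Proof.* A lease never outlasts the licence under which it was issued. So all motorcycles alive at $a$ are licensed throughout $B$, and $U(B')=\emptyset$.

Leases issued inside $B$ expire by $b$, and deadlines do not increase. Hence $I_j(B')\subseteq I_j(B)$. Old points remain old, so $o_i(B')\le o_i(B)$ while $i$ is alive. This proves part 1.

Suppose $i$ and $j$ conflict at $B'$. Neither meets another stored segment before their crossing point, and that point is not old. So $t_{ij}<o_i(B)$ and $t_{ji}<o_j(B)$. Each of these two times exceeds $a$. Each is either at most $b$, or covered by a lease already held just after step 3 of $B$. Therefore $t_{ij}\in I_i(B)$ and $t_{ji}\in I_j(B)$.

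If both motorcycles had been leased just after step 3 of $B$, their stored segments would have met. This proves part 2. If $i\in M(B)$, then $I_i(B)\subseteq B$, which gives part 3. ∎

Define the *level* of $i$ by

$$\lambda_i(B)=\begin{cases}0&\text{if } i \text{ is quiet},\\ 1+\lceil\log|Z_i(B)|\rceil&\text{otherwise.}\end{cases}$$

It is at most $\log n+2$. By Lemma 7, it never increases down the recursion tree.

**Lemma 8.** Consider only blocks with $U=\emptyset$.

1. Let $i$ have proposal $m_i$ at $B$, and let $B'$ be a child of $B$. Then $\lambda_i(B')<\lambda_i(B)$ in each of these cases:
   - $B'\subseteq(a,m_i]$;
   - $B'\subseteq(m_i,b]$, and either $i$ is not capped or $\kappa_i\le m_i$.
2. On any downward path, there are at most two blocks $B$ at which $i$ is quiet and belongs to $M(B)$.

*Proof.* For part 1, first suppose $Z_i(B)=\{j\}$. The child cannot contain both $t_{ij}$ and $t_{ji}$, so $i$ is quiet there.

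Now let $z=|Z_i(B)|\ge2$. In the first case, $|Z_i(B')|\le\lfloor z/2\rfloor$. In the second case, either $|Z_i(B')|\le\lceil z/2\rceil$ or $i$ is no longer alive. In each case the level drops.

For part 2, let $i\in M(B)$ be quiet, and suppose it conflicts with $j$ at a proper descendant $B'$. By Lemma 7, $Z_i(B)=\{j\}$, so $t_{ji}>b$. After the conflict $j$ is free, so $t_{ji}\notin I_j(B')$. Thus $Z_i(B')=\emptyset$. By Lemma 7 again, $i$ has no conflict below $B'$. ∎

**Lemma 9.** There is a bound $\Delta=O(\log^3n)$ such that, with probability at least $1/2$, the recursion has at most $\Delta$ levels.

*Proof.* We bound the two parts of a downward path separately.

**Blocks with $U\ne\emptyset$.** Every alive motorcycle outside $U(B)$ is licensed throughout $B$. Hence $U(B')\subseteq U(B)$ for each child $B'$. Just after step 2, define

$$\Phi(B)=\sum_{i\in U(B)}\bigl(W+1-\text{number of windows opened by } i\bigr).$$

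Then $|U(B)|\le\Phi(B)\le W|U(B)|$.

Let $m$ be the median at which $B$ is cut. In the left child, step 1 advances nobody, so the members with horizon at least $m$ become licensed. In the right child, each member whose horizon was at most $m$ has crashed or has opened another window.

In either child, $\Phi$ has dropped by at least $|U(B)|/2\ge\Phi(B)/(2W)$. So $U$ is empty after $O(W\log n)=O(\log^3n)$ levels.

**Blocks with $U=\emptyset$.** Every block ends at $T$, at some $t_{ij}$, or at a time when a ray meets a slab boundary. These times form a fixed set of size $O(n^2)$. Fix one of them, $t^*$, and follow the non-leaf blocks that contain $t^*$ and have $U=\emptyset$.

Divide this path into *phases*. At the first block $B_0$ of a phase, put $C=M(B_0)$. A new phase starts at the first block with $|M(B)|\le|C|/2$. There are at most $\log n+1$ phases.

For a block $B$ of the phase, put $C'=C\cap M(B)$. By Lemma 7(2),

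$$|C'|\ge|M(B)|/2\ge|C|/4.$$

Condition on the execution up to the sampling at $B$. Divide $C'$ into four classes:

- $S$: the quiet motorcycles;
- $L$: those with $t^*\le m_i$;
- $R$: those with $t^*>m_i$ that are not capped or have $\kappa_i\le m_i$;
- $G$: those with $t^*>m_i$ that are capped and have $\kappa_i>m_i$.

The *type* of $B$ is a largest class. That class has at least $|M(B)|/8$ members, and at least $|C|/16$ members. Let $B'$ be the child containing $t^*$.

- **Type $S$.** At least $|C|/16$ members of $C$ use one of the two occurrences allowed by Lemma 8(2). We require nothing of the sample.
- **Type $L$.** We require a sample among the $\lceil|L|/2\rceil$ members of $L$ with the smallest proposals. Then $B'\subseteq(a,m_j]$ for at least half of the $j\in L$. By Lemma 8(1), at least $|C|/32$ members of $C$ drop in level.
- **Type $R$.** We require a sample among the $\lceil|R|/2\rceil$ members of $R$ with the largest proposals. Symmetrically, at least $|C|/32$ members of $C$ drop in level.
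- **Type $G$.** We require a sample in $G$. Then $B'$ gets budget $2Q$.

Each required set is determined before the sampling and has at least $|M(B)|/16$ members. It is missed with probability at most $e^{-s/16}\le n^{-4}$.

Suppose no required set is missed. Each member of $C$ accounts for at most $\log n+4$ level drops and quiet occurrences. So a phase has at most $32(\log n+4)$ blocks of types $S$, $L$ and $R$. The whole path has $O(\log^2n)$ such blocks.

At a block of type $G$, we have $Q<n$ and the budget doubles. Hence at most $\log n+1$ blocks of type $G$ are consecutive. The path therefore has length $O(\log^3n)$.

A union bound over the $O(n^2)$ choices of $t^*$, and over the first $O(\log^3n)$ blocks of each path, completes the proof. ∎

## 7. Running time

We abort and restart whenever the recursion would exceed $\Delta$ levels. By Lemma 9, the expected number of runs is at most two. It remains to bound the expected cost of one run, whether or not it is aborted.

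**Lemma 10.** We have $\sum_B|M(B)|\le2n\Delta$ and $\sum_B|U(B)|\le nW\Delta$.

*Proof.* Suppose the attempt of $i$ at $B$ hits a lease that $j$ obtained by an attempt at $B_j$. Both motorcycles are alive at the current time, and $t_{ij}\in B$ and $t_{ji}\in B_j$. By (1), either $\kappa_i\in B$ or $\kappa_j\in B_j$. Charge the conflict to one of the two attempts whose block contains its own motorcycle's crash time.

An attempt, together with its lease, takes part in at most one conflict. A motorcycle makes at most one attempt per block, and at most $\Delta$ blocks contain its crash time. So there are at most $n\Delta$ conflicts.

If $i\in U(B)$, then its current horizon lies in $B$. Blocks of equal depth are disjoint, and $i$ has at most $W$ horizons in total. This gives the second bound. ∎

Let $\mu(B)$ be the sum of $|M(B')|$ over $B$ and its descendants. By Lemma 10,

$$\sum_B\mu(B)\le2n\Delta^2=O(n\log^6n).$$

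**Blocks.** A non-leaf block has $U\cup M\ne\emptyset$ and at most $s+1$ children. So there are $O(n\log^6n)$ blocks.

**Attempts.** Suppose a motorcycle is free on entry to a child of $B$. Either it belongs to $U(B)\cup M(B)$, or its lease was revoked in an earlier descendant of $B$. The total number of free motorcycles on entry to blocks is therefore at most

$$n+(s+1)\sum_B\bigl(|U(B)|+\mu(B)\bigr)=O(n\log^7n).$$

This also bounds, up to a constant factor, the numbers of licences, attempts and changes to stored segments.

**Budgets.** Suppose $B$ gives a child budget $2Q$ because of motorcycle $i$. By then, the track of $i$ contains its crossing points with the first $Q$ members $j$ of $Z_i(B)$.

Each such $j$ either belongs to $M(B)$, or held a lease that lasted through $B$ and contained the crossing point. In the latter case, disjointness shows that the lease has been revoked in a descendant of $B$. Hence $Q\le\mu(B)$. Writing $Q(B)$ for the budget of $B$, we obtain

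$$\sum_BQ(B)\le\#\text{blocks}+2(s+1)\sum_B\mu(B)=O(n\log^7n).$$

**Ray shooting.** An attempt uses one query of Lemma 5, and a probe uses $O(Q)$ queries. Each also uses one more query for every piece boundary that it passes.

A motorcycle makes at most one attempt and one probe per block, and blocks of equal depth are disjoint. Every piece boundary is the exit point of an offered chord. So there are at most $2\Delta N$ extra queries, where $N$ is the number of offers.

By Lemma 4 and the bounds above, the expected number of queries is $O(n\log^8n)$. They cost $O(n\log^{11}n)$. The remaining work in probes is $O\bigl(s\log n\sum_B(Q(B)+|M(B)|)\bigr)$, which is smaller.

**Windows and snapshots.** Offers, swaps and a priority queue of horizons cost $O(n\log^5n)$ in expectation. Building the $\Delta$ indexes costs $O(n\log^8n)$. Each swap or piece change is replayed at most once per depth, for an expected total of $O(n\log^{10}n)$.

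**Stored segments.** Each of the $O(n\log^7n)$ changes is applied to at most $\Delta$ indexes, at cost $O(\log^5n)$ each. This totals $O(n\log^{15}n)$ and dominates the other terms.

Together with Lemma 6, this proves Theorem 1. ∎

## 8. Straight skeletons

A polygon induces one motorcycle at each reflex vertex. Its velocity is that of the vertex when the polygon's edges move inwards at unit speed. The edges act as walls. The polygon is non-degenerate if no two motorcycles are ever at the same point at the same time, up to and including their crashes.

We use the following result.

> **Theorem (Cheng, Mencel and Vigneron [3, Theorem 1]).** Given a polygon, possibly with holes, with $n$ vertices of which $r$ are reflex, and given its induced motorcycle graph, its straight skeleton can be computed in $O(n\log n\log r)$ time.

It remains to bring the induced instance into general position.

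**Lemma 11.** Fix a non-degenerate polygon and the starting points of its motorcycles. As functions of the velocities, the crash times are continuous at the induced velocities.

*Proof.* Take a sequence of velocities converging to the induced ones. The crash times are eventually bounded above and bounded away from zero. Pass to any subsequence on which they converge, to values $\kappa'_i$. We show that $\kappa'=\kappa$.

Suppose not. Among the $i$ with $\kappa'_i\ne\kappa_i$, choose one minimizing $t=\min(\kappa_i,\kappa'_i)$. Then $\min(\kappa_j,t)=\min(\kappa'_j,t)$ for all $j$. Put $x=p_i(t)$.

Suppose $t=\kappa'_i<\kappa_i$. Taking limits of crash points shows that $x$ is on the boundary, or that $x=p_j(t')$ for some $j\ne i$ with $t'\le\min(t,\kappa'_j)\le\kappa_j$. So $i$ crashes by time $t$ in the original instance, a contradiction.

Suppose instead that $t=\kappa_i<\kappa'_i$. There are three cases.

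- **The point $x$ is on the boundary and is not a reflex vertex.** The ray leaves the polygon at $x$, so nearby rays meet the boundary near $x$.
- **The point $x$ is a reflex vertex.** Its two edges and the initial track of its motorcycle form three angles smaller than $\pi$. Every nearby ray meets one of these three segments near $x$.
- **The point $x$ is interior.** By non-degeneracy, the first motorcycle $j$ to reach $x$ arrives strictly before $t$ and passes through $x$. Its line differs from $\ell_i$, since otherwise $i$ would have met its track earlier. In the perturbed instances, $j$ therefore still crosses the ray of $i$ near $x$ before $i$ arrives.

Each case gives $\kappa'_i\le t$, a contradiction. ∎

*Proof of Theorem 2.* Rotate the polygon so that no edge is vertical. Perturb the velocity coordinates by independent symbolic infinitesimals. Then no motorcycle's line passes through a vertex other than its own start, and the forbidden concurrences and ties disappear.

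Using a still smaller infinitesimal $\eta$, shorten each edge at both ends, and start each motorcycle from $p_i(\eta)$ at time $\eta$. This changes no crash. After shifting time by $\eta$, the instance is in general position.

Every test in our algorithm is the sign of a constant-degree polynomial in the data of $O(1)$ objects. The symbolic perturbation therefore costs only a constant factor.

Theorem 1 gives the perturbed crash times, each as a rational expression of constant size. By Lemma 11, their limits are the crash times of the induced motorcycle graph. The theorem of [3] now yields the straight skeleton. ∎
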